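\documentclass[reqno]{amsproc}
\usepackage{amsmath,amssymb,enumerate}

\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}
\newtheorem{lemma}{Lemma}
\newtheorem{corollary}{Corollary}
\theoremstyle{remark}
\newtheorem{remark}{Remark}
\numberwithin{equation}{section}

\def\be{\begin{equation}}
\def\ee{\end{equation}}
\def\C{{\mathbb C}}
\def\R{{\mathbb R}}
\def\Z{{\mathbb Z}}
\def\Q{{\mathbb Q}}
\def\HH{{\mathbb H}}
\def\PP{{\mathbb P}^1}
\def\EE{{\mathbb E}}
\def\a{\alpha}
\def\b{\beta}
\def\l{\lambda}
\def\s{\sigma}
\def\e{\varepsilon}
\def\f{\frac}
\def\Xt{\widetilde{X}}
\def\Ct{\widetilde{C}}

\begin{document}

\title{The Prym bundle and the Laplace spectrum}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The Hodge and Prym classes compute sums of Lyapunov exponents of the Teichm\"uller flow. We study the individual exponents. A Belyi map defines both a surface glued from equilateral triangles and an arithmetic Teichm\"uller curve. We prove that, as the triangulation is subdivided, the rescaled top of the Lyapunov spectrum of the curve converges to the Laplace spectrum of the surface, eigenvalue by eigenvalue. We also show that the top exponent of the Prym bundle twisted by a small character is analytic in the character, and that its Hessian is an explicit multiple of the Hodge metric.
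\end{abstract}

\maketitle

\section{Introduction and statement of results}

Relations between divisor classes on moduli spaces of differentials have a dynamical meaning. By the formula of Kontsevich \cite{K} and Forni \cite{F1}, the normalized degree of the Hodge bundle is the sum of the non-negative Lyapunov exponents of the Teichm\"uller flow. Korotkin and Zograf \cite{KZ} computed the Hodge and Prym classes on the space of quadratic differentials from the asymptotics of two Bergman tau functions. Eskin, Kontsevich and Zorich \cite{EKZ} found the corresponding sums of exponents from the asymptotics of the determinant of the flat Laplacian.

Much less is known about the individual exponents. In \cite[Problem 16]{Z} it is asked what they are, how they behave in large genus, and whether they too are related to characteristic numbers. They have been computed when the Hodge bundle splits into pieces so small that the sum formula applies to each exponent separately \cite{BM,EKZ2}. In general, their partial sums are bounded below by degrees of subbundles, and this shows that the first exponents of hyperelliptic components tend to $1$ in large genus \cite{Yu,EKMZ}. In all these results the answer is a degree.

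Here we find the asymptotics of the individual exponents near $1$ for a large class of Teichm\"uller curves. The answer is of a different kind: it consists of the individual eigenvalues of a flat Laplacian.

Let $f:C\to\PP$ be a Belyi map of degree $d$, that is, a cover branched at most over $0,1,\infty$. The quadratic differential $df^2/\big(f(f-1)(f-a)\big)$ on $C$ has the canonical double cover
\be\label{family}
w^2=f(f-1)(f-a),\qquad a\in\PP\setminus\{0,1,\infty\}.
\ee
As $a$ varies, these covers sweep out an arithmetic Teichm\"uller curve. The construction is due to M\"oller \cite{Mo}, see also \cite{N,GH}. We denote the non-negative Lyapunov exponents of this curve by
$$1=\l_1(f)\geq\l_2(f)\geq\dots$$
Since $C$ does not move, the positive exponents all belong to the Prym bundle. By \cite[Theorem 2]{EKZ} their sum is $\f14(d+\sum 1/e)$, where $e$ runs over the odd ramification indices of $f$ above $0,1,\infty$.

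The metric ${\rm const}\cdot|d\zeta|/|\zeta(\zeta-1)|^{2/3}$ of area $1$ makes $\PP$ the union of two equilateral triangles. Its pullback makes $C$ an {\em equilateral surface} of area $d$. Let
$$0=\mu_1<\mu_2\leq\mu_3\leq\dots$$
be the eigenvalues of the (Friedrichs) Laplacian $\Delta$ of this surface. Cutting every triangle into $N^2$ equal ones gives the triangulation of another Belyi map $f_N:C\to\PP$, of degree $dN^2$. Our main result is

\begin{theorem}\label{main}
For every Belyi map $f$ and every $k\geq1$,
\be
\lim_{N\to\infty}N^2\big(1-\l_k(f_N)\big)=\f{\mu_k}{2\pi}\;.
\ee
\end{theorem}

For instance, the identity map of $\PP$ gives Teichm\"uller curves of hyperelliptic surfaces with $1-\l_2\sim 4\pi/(3\sqrt3\,N^2)$.

The constant $1/2\pi$ comes from a second result. Call $f$ {\em odd} if each of the functions $f$ and $f-1$ has a zero of odd order. Every curve over $\overline{\Q}$ carries an odd Belyi map, since any Belyi map $f$ can be replaced by $(1-f^3)^3$. For $\xi\in H^1(C,\R)$, twist the Prym bundle of (\ref{family}) by the character $e^{2\pi i\xi}$ of $\pi_1(C)$, and let $\l(\xi)$ be the top exponent of the twisted bundle. If $\xi$ is rational, $\l(\xi)$ is an ordinary exponent: it belongs to the Belyi map obtained by composing $f$ with the corresponding cyclic cover of $C$.

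\begin{theorem}\label{germ}
If $f$ is odd, then $\l(\xi)$ is real analytic near $\xi=0$, and
\be\label{hess}
\l(\xi)=1-\f{2\pi}{d}\,\|\xi\|^2+O(\|\xi\|^4)\;,
\ee
where $\|\xi\|^2=\int_C\xi\wedge*\xi$ is the Hodge norm on $C$.
\end{theorem}

Thus, while the sum of the exponents sees only the ramification indices, the individual exponents see the period matrix and the Laplace spectrum. It also follows that many of them are not rational numbers of polynomially bounded height (Corollary \ref{height}). We do not prove that any single exponent is irrational, and our results do not concern the exponents of whole strata.

The proofs follow a point of the double cover as it is carried along a Teichm\"uller geodesic. Its image diffuses on the fixed curve $C$, and exponents close to $1$ are the slow modes of this diffusion. For a single pseudo-Anosov map, the link between decay of correlations and the action on cohomology is the theorem of Faure, Gou\"ezel and Lanneau \cite{FGL}; abelian covers are treated in \cite{ACRT}. We also use Forni's variational formula and twisted cocycle \cite{F1,F2}, and Ruelle's idea of deducing analyticity from an invariant cone \cite{R}.

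Section \ref{geom} describes the family (\ref{family}) in flat terms. Section \ref{var} contains the variational formula for the Hodge norm and the computation of the mean square displacement of a point. In Section \ref{twist} we study the twisted bundles and prove Theorem \ref{germ}. In Section \ref{asymp} we show that parallel transport in the Prym bundle of $f_N$ converges to the heat flow on $C$, and deduce Theorem \ref{main}. The letter $A$ denotes constants that may depend on $f$, but never on $N$ or on the geodesic.

\section{Geometry of the family of double covers}\label{geom}

Let $T=\R^2/(2\Z)^2$. For $z$ in the upper half-plane $\HH$, give $T$ the complex coordinate $x+zy$. Let $\wp_z:T\to\PP$ be the even elliptic function of degree two that sends $(1,0),(0,1),(1,1)$ to $0,1,\infty$, and put $a(z)=\wp_z(0)$.

The curve (\ref{family}) with $a=a(z)$ is the normalized fiber product of $f$ and $\wp_z$. It covers $T$ with branching over three points that do not depend on $z$. Hence all these curves are a single connected square-tiled surface $X$, made of $4d$ unit squares, with varying complex structure. The other projection is a double cover
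$$\pi_z:X\to C,$$
branched in particular at all points over $a(z)$. Its involution $\iota$ covers $-1$ on $T$. Put $Z=f^{-1}\{0,1,\infty\}$. For fixed $p\in X$ the map $z\mapsto\pi_z(p)$ is holomorphic. Either it is a constant belonging to $Z$, in which case we call $p$ {\em immobile}, or it omits $Z$.

Let $\Gamma\subset\Gamma(2)$ consist of the matrices with diagonal entries congruent to $1$ modulo $4$. It acts on $T$, and it acts on $\HH$ so that $\wp_{\gamma z}\circ\gamma=\wp_z$. The function $a$ identifies $\HH/\Gamma$ with $\PP\setminus\{0,1,\infty\}$, which has area $2\pi$ in curvature $-1$. On the fiber product we get an affine action of $\Gamma$ that commutes with $\iota$ and satisfies
\be\label{equiv}
\pi_{\gamma z}\circ\gamma=\pi_z\;.
\ee
The invariant part of $H^1(X,\R)$ is $H^1(C,\R)$, with constant Hodge norm. The anti-invariant part $V$ is the fiber of the (flat) Prym bundle.

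We will need explicit representatives for classes in $V$. Each of the $d$ points of $X$ over $0\in T$ is the center of a $2\times2$ square, which we call a {\em block}. The blocks tile $X$, and $\iota$ rotates each of them by $\pi$. Therefore any anti-invariant cochain on the unit edges bounding the blocks sums to zero around each block, so it is a cocycle. On the boundary of a block take its primitive that is odd and linear on each edge. Extend it linearly over the eight triangles with apex at the center, where it is given the value $0$. The differentials of these functions glue to a closed piecewise constant form on $X$, the {\em Whitney form} of the cochain. The forms $dx$ and $dy$ are their own Whitney forms.

Finally we describe the subdivision. There is a map $\Phi:\C\to\PP$, locally isometric for the equilateral metric away from $0,1,\infty$ and triply branched over these points. It is the quotient by $\Lambda\rtimes\Z/3$, where $\Lambda$ is a hexagonal lattice. The identity $L_N(\Phi(u))=\Phi(Nu)$ defines a Belyi map $L_N$ of degree $N^2$ that sends $\{0,1,\infty\}$ into itself, and
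$$f_N=L_N\circ f\;.$$
Near a point of $C\setminus Z$ there is a flat coordinate $u$ with $f_N=\Phi(Nu)$. The ramification indices of $f_N$ are at most $3d$.

\section{Variational formulas}\label{var}

\subsection{The Hodge norm}
Let $\nu$ be the flat area form on $X$ of total mass $1$. We parametrize a geodesic ray $z_t$, $t\geq0$, in $\HH$ with hyperbolic speed $2$, which is the normalization $\l_1=1$. There are real linear combinations $\a,\b$ of $dx,dy$ with $\a\wedge\b=\nu$ such that
$$\a_t=e^{-t}\a,\qquad\b_t=e^t\b$$
is an orthonormal coframe for the flat metric of the complex structure $z_t$. We write $|\cdot|_t$ for the pointwise norm and $\|\cdot\|_t$ for the Hodge norm. For 1-forms $\theta,\theta'$ and $s\leq t$ we have
\be\label{wedge}
\a_s\wedge\b_t=e^{t-s}\nu\;,\qquad|\theta\wedge\theta'|\leq e^{t-s}|\theta|_s|\theta'|_t\,\nu\;.
\ee

Write the harmonic representative of a class $c$ at time $t$ as $c_1\a_t+c_2\b_t$. For real $c$ the function $c_1-ic_2$ is holomorphic away from the vertices of the squares. For $c\in V$ it is also $\iota$-invariant.

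\begin{lemma}[cf.\ \cite{F1}]\label{forni}
If $c(t)=e^{-t}c(0)$, then
\be\label{diss}
\f{d}{dt}\|c(t)\|_t^2=-4\int_X|c_2(t)|^2\,\nu\;.
\ee
\end{lemma}
\begin{proof}
The harmonic form minimizes the $L^2$ norm in its class, so it may be kept fixed when we differentiate. For a fixed form the derivative of the squared norm is $2\int(|c_1|^2-|c_2|^2)\nu$. The factor $e^{-t}$ adds $-2\int(|c_1|^2+|c_2|^2)\nu$.
\end{proof}

\subsection{Displacement of points}
Let $\Ct$ be the universal abelian cover of $C$, and let $\Xt$ be its pullback to $X$. The maps $\pi_z$, $\iota$ and the action of $\Gamma$ lift to $\Xt$, and (\ref{equiv}) still holds. We represent $\xi\in H^1(C,\C)$ by a harmonic form. Let $F^\xi$ be its primitive on $\Ct$ vanishing at a base point, and put $F_z^\xi=F^\xi\circ\pi_z$. The {\em displacement}
$$S_\xi(z,z')=F^\xi_{z'}-F^\xi_z$$
is a function on $X$. By $\EE$ we denote the average over geodesic rays with respect to the Liouville probability measure on the unit tangent bundle of $\HH/\Gamma$.

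\begin{lemma}\label{variance}
For real $\xi$ we have $|S_\xi(z,z')|\leq A\|\xi\|\,{\rm dist}(z,z')$ and $\int_XS_\xi\,\nu=0$. Moreover,
\be\label{meansq}
\EE\int_XS_\xi(z_0,z_t)^2\,\nu=\f{\|\xi\|^2}{\pi d}\,\log\cosh t\;.
\ee
\end{lemma}
\begin{proof}
The form $\xi$ is bounded in the hyperbolic metric of $C\setminus Z$, so the first claim follows from the Schwarz lemma. The sum of $S_\xi$ over a fiber of $X\to T$ is an integral of the trace $f_*\xi$. This trace vanishes, which gives the second claim.

The function $F^\xi_z(p)$ is harmonic in $z$. Put $e(z)=\int_X|\nabla_zF_z^\xi|^2\nu$. This function is bounded and $\Gamma$-invariant; let $\bar e$ be its mean. We have $\nabla^2_{z'}\int S_\xi(z,z')^2\nu=2e(z')$. The radial solution of $\nabla^2\psi=1$ with $\psi(0)=0$ equals $2\log\cosh t$ at distance $2t$. Applying Green's formula in the disc of radius $2t$ and averaging over its center, we find that the left side of (\ref{meansq}) is $4\bar e\log\cosh t$.

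To compute $\bar e$, let $\rho=f_*(\xi\wedge*\xi)$. This measure on $\PP$ has mass $\|\xi\|^2$, and its density lies in $L^p$ for some $p>1$. Hence its logarithmic potential $H$, with $\nabla^2H=\rho$ on $\C$, satisfies
$$H(\zeta)=\f{\|\xi\|^2}{2\pi}\log^+|\zeta|+O(1)\;.$$
The image of $\nu$ under $f\circ\pi_z$ is the probability measure $\omega_a$, $a=a(z)$, with density proportional to $|\zeta(\zeta-1)(\zeta-a)|^{-1}$. The sum of $|\nabla_zF^\xi_z|^2$ over the fiber of $q\in T$ is $\nabla_z^2H(\wp_z(q))$. Integrating over $q$, we get
$$d\cdot e=\nabla^2U\;,\qquad U(a)=\int H\,d\omega_a\;.$$

The form of the density shows that $\int\log^+|\zeta|\,d\omega_a$ is bounded for $|a|\leq2$, and that $\int\log^+|\zeta|^{-1}d\omega_a$ is bounded for $|a|\geq2$. The involution $\zeta\mapsto a/\zeta$ preserves $\omega_a$, so $\int\log|\zeta|\,d\omega_a=\f12\log|a|$. Thus the subharmonic function $U$ is bounded near $0$ and $1$, and
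$$U(a)=\f{\|\xi\|^2}{4\pi}\log|a|+O(1)\quad\text{as }a\to\infty\;.$$
The mass of $\nabla^2U$ on $\C\setminus\{0,1\}$ is therefore $\|\xi\|^2/2$, and $\bar e=\|\xi\|^2/(4\pi d)$.
\end{proof}

\begin{remark}
The last computation amounts to integrating the Betti form over a section of the Legendre family with constant abscissa. Such integrals are canonical heights, see \cite{CDMZ}.
\end{remark}

\section{Twisted Prym bundles}\label{twist}

In this section $f$ is odd.

\subsection{Definition and behavior at the cusps}
For $\xi\in H^1(C,\C)$ consider the anti-invariant forms on $\Xt$ that are multiplied by $e^{2\pi i\xi(g)}$ under each deck transformation $g$. Let $V_\xi$ be their first cohomology; thus $V_0=V\otimes\C$. Since $\iota$ has fixed points, there is no cohomology in degree $0$, and by duality there is none in degree $2$. So the spaces $V_\xi$ form a holomorphic vector bundle over $H^1(C,\C)$.

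The group $\Gamma$ acts on each $V_\xi$, and $\int_Xc\wedge c'$ is an invariant perfect pairing of $V_\xi$ with $V_{-\xi}$. Whitney forms are defined as before. For real $\xi$ the space $V_\xi$ has a Hodge norm at every $z$, and $\l(\xi)$ is the top Lyapunov exponent for this norm.

\begin{lemma}\label{cusp}
Let $\gamma\in\Gamma$ generate the stabilizer of a cusp. For small $\xi$ there is an isomorphism $G_\xi:V_0\to V_\xi$ that commutes with $\gamma$, is holomorphic in $\xi$, and is the identity for $\xi=0$.
\end{lemma}
\begin{proof}
We treat the cusp $a=0$. We use only that $f$ has an odd ramification index over one of the two other branch values, so the argument applies to all three cusps.

Split the curve (\ref{family}) into $X'=\{|f|\leq1/2\}$ and $X''=\{|f|\geq1/2\}$. The image of $X'$ in $C$ is a union of discs, on which we trivialize the character. This gives maps
$$H^1(X',\partial X')^-\xrightarrow{\;i_\xi\;}V_\xi\xrightarrow{\;r_\xi\;}H^1(X')^-,$$
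in which the outer spaces and the composition $r_\xi i_\xi$ do not depend on $\xi$. Up to $\iota$, the monodromy around $a=0$ is supported in $X'$. So $\gamma$ acts as $\pm(1+i_\xi vr_\xi)$, where the sign and the variation map $v$ do not depend on $\xi$.

The image of $X''$ in $C$ is connected, and $X''$ contains a fixed point of $\iota$ because $f$ is odd. Hence $X''$ has no anti-invariant twisted cohomology in degree $0$, and $i_\xi$ is injective. By duality $r_\xi$ is surjective. Let $j_\xi$ be a right inverse of $r_\xi$ holomorphic in $\xi$.

Define $G_\xi$ as $i_\xi i_0^{-1}$ on the image of $i_0$. On a complement to this image define it as $1+j_\xi(r_0-r_\xi)$, using a holomorphic trivialization of the bundle $V_\xi$. Then $G_\xi i_0=i_\xi$ and $r_\xi G_\xi=r_0$, so $G_\xi$ commutes with $\gamma$.
\end{proof}

Using a partition of unity on $\HH/\Gamma$, we extend these maps to a smooth $\Gamma$-equivariant family $G_\xi(z):V_0\to V_\xi$, $z\in\HH$, holomorphic in $\xi$, with $G_0={\rm id}$. For small $\xi$ it consists of isomorphisms. It is locally constant outside a closed $\Gamma$-invariant set $K$ with $K/\Gamma$ compact. We take $K$ to be the complement of a family of open horoballs at mutual distance at least $1$. For a given ray, $n(s,t)$ denotes the time it spends in $K$ between the moments $s$ and $t$.

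\subsection{An invariant cone}

\begin{proposition}\label{cone}
There is a ball $\mathcal B\subset H^1(C,\C)$ centered at $0$ such that every ray has holomorphic functions $b_t$ on $\mathcal B$, $t\geq 0$, with the following properties.
\begin{enumerate}[(i)]
\item We have $b_0=0$, $b_t(0)=0$ and $|b_t-b_s|\leq A\,n(s,t)$.
\item If $s\leq t$ and $z_s,z_t\in K$, then
\be\label{charf}
e^{b_t(\xi)-b_s(\xi)}=\int_Xe^{-2\pi iS_\xi(z_s,z_t)}\,(1+R_\xi)\,\nu\;,
\ee
where the function $R_\xi$ on $X$ is holomorphic in $\xi$ and $|R_\xi|\leq A\|\xi\|$.
\item For each real $\xi\in\mathcal B$ and almost every ray, ${\rm Re}\,b_t(\xi)/t\to\l(\xi)-1$.
\end{enumerate}
\end{proposition}
\begin{proof}
For $c\in V_\xi$ put $x(t)=e^{-t}G_\xi(z_t)^{-1}c\in V_0$. Then $\dot x=-x+\mathcal Ax$, where the operator $\mathcal A$ vanishes outside $K$ and has norm at most $A\|\xi\|$ in $K$. The orthogonal complement of $\a$ is $W=\{w:\int w\wedge\b=0\}$ for all $t$. Write
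$$x=e^{b}(\a_t+w)\;,\qquad w\in W\;.$$
Then $\dot b=\int\mathcal A(\a_t+w)\wedge\b_t$, and by Lemma \ref{forni}
$$\f{d}{dt}\|w\|_t^2=-4\int|w_2|^2\nu+2\,{\rm Re}\,\big\langle\mathcal A(\a_t+w)-\dot b\,w,\;w\big\rangle_t\;.$$

A real-valued holomorphic function is constant, so $w_2=0$ forces $w\in\C\a\cap W=0$. By compactness, $\int|w_2|^2\nu\geq\delta\|w\|_t^2$ for some $\delta>0$ whenever $z_t\in K$. If $\mathcal B$ is small, the derivative above is therefore non-positive for $1\leq\|w\|_t\leq2$. So the cone $\|w\|_t\leq1$ is forward invariant. In this cone $|\dot b|\leq A$, and $\dot b=0$ outside $K$.

Let $b_t,w_t$ be the solution with $x(0)=\a$. It is holomorphic in $\xi$ and vanishes at $\xi=0$. This proves (i).

For (ii), note that
$$e^{b_t-b_s}=e^{s-t}\int_XG_\xi(z_s)(\a_s+w_s)\wedge c'\;,$$
where $c'\in V_{-\xi}$ represents the functional $\int G_\xi(z_t)^{-1}(\cdot)\wedge\b_t$. At $\xi=0$ the two classes in this integral are $\a_s$ and $\b_t$. Choose a lift of $V_\xi$ to cochains that is holomorphic in $\xi$ and, at $\xi=0$, sends $dx,dy$ to themselves. Move $z_s$ into a fixed compact subset of $\HH$ by an element of $\Gamma$, take the Whitney form of the first class there, and move back. Do the same for $z_t$ and the second class. By (\ref{equiv}) we obtain representatives
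$$e^{2\pi iF^\xi_{z_s}}(\a_s+\theta)\;,\qquad e^{-2\pi iF^\xi_{z_t}}(\b_t+\theta')\;,$$
where $\theta,\theta'$ are forms on $X$, holomorphic in $\xi$, with $|\theta|_s,|\theta'|_t\leq A\|\xi\|$. Now (\ref{charf}) follows from (\ref{wedge}).

For (iii), let $y$ be a solution with $y(0)\in W$ and $\|y(0)\|_0\leq1$. For all complex $|\zeta|\leq1$ the solution $x+\zeta y$ stays in the cone, so its $\a_t$-component never vanishes. Hence the $\a_t$-component of $y$ is at most $|e^{b_t}|$, and $\|y\|_t\leq A|e^{b_t}|$. Thus $x$ has the maximal growth rate. Over $K$ the maps $G_\xi^{\pm1}$ are bounded for the Hodge norms, which gives the limit along the times spent in $K$. For almost every ray the last such time before $t$ is $t-o(t)$, and $b_t$ is constant outside $K$.
\end{proof}

\subsection{Proof of Theorem \ref{germ}}
The holomorphic functions $\big(b_t(\xi)+\overline{b_t(\bar\xi)}\big)/2t$ are uniformly bounded on $\mathcal B$. For almost every ray they converge on a countable dense set of real $\xi$, hence locally uniformly on $\mathcal B$. By (iii) the limit extends $\l-1$. So $\l$ is analytic, and the derivatives converge too.

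Fix a real $\xi$, and let primes denote derivatives at $0$ in the direction $\xi$. Let $Y(s,t)$ be the $L^2(\nu)$ norm of $S_\xi(z_s,z_t)$. Differentiate (\ref{charf}) and use $\int S_\xi\nu=0$. For $z_s,z_t\in K$ we get
$$b_t'-b_s'=O(1)\;,\qquad b_t''-b_s''=-4\pi^2Y(s,t)^2+O(1+Y(s,t))\;.$$
Together with (i) this gives $Y(s,t)^2\leq A(1+n)$, where $n=n(s,t)$, and then
\be\label{second}
b_t''-b_s''=-4\pi^2Y(s,t)^2+O(\sqrt{1+n})\;.
\ee

Apply (\ref{second}) between the first and the last visit to $K$ during $[0,t]$. The length of an excursion into a cusp is square integrable for the Liouville measure, and $S_\xi$ is Lipschitz. Hence the initial and final excursions change $Y$ by an amount bounded in $L^2(\EE)$, uniformly in $t$, and they do not change $b$. The same bound covers segments that miss $K$. Therefore
$$\EE\,b_t''=-4\pi^2\,\EE\,Y(0,t)^2+O(\sqrt t)\;.$$
By bounded convergence and (\ref{meansq}), $\l''=-4\pi\|\xi\|^2/d$. Complex conjugation shows that $\l$ is even, and (\ref{hess}) follows. \qed

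\subsection{The hexagonal torus}
Apply the above to the odd Belyi map $E=\C/\Lambda\to\PP$ of degree $3$ induced by $\Phi$. Its surface $X_E$ is the genus four cyclic cover with degenerate spectrum of \cite{FMZ}. From now on $K$ is the set chosen for this map. Let $S=S_{du}$ be the complex displacement in the plane.

\begin{lemma}\label{hex}
Every ray has a real function $\tau$ with $|\tau(t)-\tau(s)|\leq A\,n(s,t)$, such that $\tau(t)/t\to1/2\pi$ for almost every ray and the following holds. Let $z_s,z_t\in K$, $n=n(s,t)$ and $S=S(z_s,z_t)$. Then
\be\label{moments}
\int S\,\nu=\int S^2\nu=0\;,\qquad\int|S|^2\nu=4(\tau(t)-\tau(s))+O(\sqrt{1+n})\;.
\ee
Moreover, $z_s$ and $z_t$ are joined by a path $\Pi$ such that $M=\max_{z,z'\in\Pi}|S(z,z')|$ satisfies $\int M^6\nu\leq A(1+n)^3$.
\end{lemma}
\begin{proof}
The rotation of $E$ of order three lifts to $X_E$, preserves $\nu$, and multiplies $S$ by a primitive cube root of unity. This gives the first two equalities. Take $\xi={\rm Re}\,du$, so that $\|\xi\|^2=3$ and $Y^2=\f12\int|S|^2\nu$. Put $\tau(t)=-{\rm Re}\,b_t''/8\pi^2$. The claims about $\tau$ follow from (i), (\ref{second}) and $\l''=-4\pi$.

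Next apply (\ref{charf}) to $i\xi$, where $\xi$ is real and its norm is a small multiple of $(1+n)^{-1/2}$. Then ${\rm Re}(1+R)\geq1/2$, and $|b_t-b_s|\leq A\|\xi\|+An\|\xi\|^2\leq A$. So $\int e^{2\pi S_\xi}\nu\leq A$, whence
$$\|S\|_{L^6}\leq A\sqrt{1+n}\;.$$
Cut $[s,t]$ at the moments when $n(s,\cdot)$ first reaches each integer. By dyadic decomposition, the maximum of $|S|$ between these moments has $L^6$ norm at most $A\sum_{l\geq0}2^{l/6}(2^{-l}(1+n))^{1/2}\leq A\sqrt{1+n}$.

Let $\Pi$ be the geodesic segment with every excursion into a horoball replaced by an arc of its boundary. Between two consecutive moments there are boundedly many excursions. So it remains to bound $S(z,z')$ for $z,z'$ on one boundary horocycle.

Let $\gamma$ generate the stabilizer of this horocycle, and consider the cylinders of $\Xt_E$ in the direction fixed by $\gamma$. They are compact, because the image in $\PP$ of a core curve of $T$ encircles one of the points $0,1,\infty$, over which $\Phi$ has order three. There are finitely many of them modulo $\Lambda$. Each has an immobile point $q$ on its boundary, and $\gamma$ permutes them. Write a point of the horocycle as $\gamma^jz$, with $z$ in a compact arc. For $p$ in a cylinder adjacent to $q$, (\ref{equiv}) gives
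$$|\pi_{\gamma^jz}(p)-\pi_{\gamma^jz}(q)|=|\pi_z(\gamma^{-j}p)-\pi_z(\gamma^{-j}q)|\leq A\;.$$
Since $\pi_{\gamma^jz}(q)$ is constant, the displacement of $p$ is bounded.
\end{proof}

The isotropy $\int S^2\nu=0$ holds along {\em every} geodesic, not only on average. This will allow us to separate the individual exponents.

\section{Asymptotics of the Prym bundle under subdivision}\label{asymp}

Now let $f$ be an arbitrary Belyi map. The symbols $X,V,\pi_z,\nu$ refer to $f_N$. On $C$ we use the equilateral area normalized to total mass $1$, and we write $\langle\cdot,\cdot\rangle$ and $\|\cdot\|$ for the product and norm in $L^2(C)$. Let $P_k$ be the orthogonal projection onto the first $k$ eigenfunctions of $\Delta$. The form domain of $\Delta$ is the Sobolev space $W^{1,2}(C)$. Points have zero capacity, so $C_c^\infty(C\setminus Z)$ is dense in it.

\subsection{From cohomology classes to functions}
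The $dN^2$ components of $f_N^{-1}(\PP\setminus[0,\infty])$ are rhombi, each made of two small triangles. Every rhombus has mass $1/(dN^2)$, both for the area on $C$ and for $(\pi_z)_*\nu$. For $c\in V$ and $z_t\in K$, regard $c_1$ as a function on $C$ by means of $\pi_{z_t}$. Let $J_tc$ be the function whose value on each rhombus is the $(\pi_{z_t})_*\nu$-average of $c_1$ over it. Then
\be\label{pyth}
\|c\|_t^2-\|J_tc\|^2=\int c_2^2\,\nu+\int(c_1-J_tc\circ\pi_{z_t})^2\nu\;\geq\;0\;.
\ee

In the next two lemmas we may assume, by (\ref{equiv}), that $z=z_t$ lies in a fixed compact subset of $\HH$. The maps $\wp_z$ are then equicontinuous, so the image under $\pi_z$ of a unit square has diameter at most $A/N$. Comparing masses, we see that a set of diameter $O(1/N)$ in $C$ meets the images of boundedly many squares.

\begin{lemma}\label{energy}
Let $z_t\in K$, $c\in V$ and $e=\int c_2^2\,\nu$. Let $u_j$ be the coefficients of $J_tc$ in an orthonormal basis of eigenfunctions. Then
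$$\|c\|_t^2-\|J_tc\|^2\leq Ae\;,\qquad\sum_j\min(\mu_j,N^2)\,u_j^2\leq AN^2e\;.$$
\end{lemma}
\begin{proof}
We use the Friedrichs inequality \cite{Fr,CD}. It says that if $g_1+ig_2$ is holomorphic and square integrable in a bounded convex plane domain, and $g_1$ has mean zero, then $\int g_1^2\leq A\int g_2^2$. The constant is bounded in terms of the ratio of the diameter to the inradius. We apply it to $c_1-ic_2$ on pairs of adjacent squares. It follows that on any edge-connected union $\Omega$ of boundedly many squares there is a constant $\kappa$ with $\int_\Omega(c_1-\kappa)^2\nu\leq A\int_\Omega c_2^2\,\nu$.

Let $v$ be a vertex of the triangulation. Each closed rhombus contains a branch point of $\pi_z$, so the union of the closed rhombi containing $v$ has connected preimage in $X$. The cone angles of $X$ are bounded, so this preimage lies in a set $\Omega_v$ of the above kind. The sets $\Omega_v$ have bounded overlap. Let $\kappa_v$ be the corresponding constants. Summing over $v$ and using (\ref{pyth}) gives the first inequality.

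On every rhombus containing $v$ we also have $(J_tc-\kappa_v)^2\leq AN^2\int_{\Omega_v}c_2^2\,\nu$. Let $g$ be linear on each small triangle, with $g(v)=\kappa_v$. Then $\|J_tc-g\|^2\leq Ae$ and $\|\nabla g\|^2\leq AN^2e$. This gives the second inequality.
\end{proof}

\begin{lemma}\label{koop}
Let $\psi$ be a Lipschitz function on $C$, and let $s\leq t$ and $z_s,z_t\in K$. For $c\in V$ with harmonic form $c_1\a_s+c_2\b_s$ at time $s$,
\be\label{transport}
\langle J_t(e^{s-t}c),\psi\rangle=\int_Xc_1\cdot(\psi\circ\pi_{z_t})\,\nu+O_\psi(\|c\|_s/N)\;.
\ee
There is also a class $c^\psi\in V$, linear in $\psi$, such that $J_sc^\psi\to\psi$ and $\|c^\psi\|_s\to\|\psi\|$ as $N\to\infty$, uniformly in the ray and in $s$.
\end{lemma}
\begin{proof}
To each edge of a block assign the integral of $\b_t$ over it, multiplied by the value of $\psi\circ\pi_{z_t}$ at its midpoint. This cochain is anti-invariant. Its Whitney form $\b_t^\psi$ is closed, and
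$$|\b_t^\psi-(\psi\circ\pi_{z_t})\b_t|_t=O_\psi(1/N)\;,$$
because $\psi\circ\pi_{z_t}$ varies by $O_\psi(1/N)$ on a block.

Compute the cohomological pairing $e^{s-t}\int c\wedge\b_t^\psi$ in two ways. The harmonic representative of $c$ at time $t$ gives the left side of (\ref{transport}) up to the stated error, since $\|e^{s-t}c\|_t\leq\|c\|_s$. The harmonic representative at time $s$ gives the right side, by (\ref{wedge}).

Define $\a_s^\psi$ in the same way, and let $c^\psi$ be its class. Then $\|J_sc^\psi\|\leq\|c^\psi\|_s\leq\|\psi\|+o(1)$, while $\langle J_sc^\psi,\psi\rangle=\int\a_s^\psi\wedge\b_s^\psi+o(1)\to\|\psi\|^2$. This proves the last claim.
\end{proof}

\subsection{The heat equation}

\begin{lemma}\label{short}
Fix $\psi\in C_c^\infty(C\setminus Z)$, a continuous function $\phi$ on $C$, and $0<h\leq1$. Suppose that $z_s,z_t\in K$ and $n(s,t)=hN^2$. Put
$$D=\psi\circ\pi_{z_t}-\psi\circ\pi_{z_s}\;,\qquad\s=(\tau(t)-\tau(s))/N^2\;.$$
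Then, as $N\to\infty$, we have $\|D\|_{L^2(\nu)}\leq A_\psi h^{1/2}+o(1)$ and
$$\Big|\int_X(\phi\circ\pi_{z_s})\,D\,\nu+\s\langle\phi,\Delta\psi\rangle\Big|\leq A_\psi h^{3/2}\|\phi\|+o(1)\;.$$
\end{lemma}
\begin{proof}
Let the support of $\psi$ be at distance more than $2\delta$ from $Z$. Cut the set of points at distance at least $\delta$ from $Z$ into finitely many pieces with piecewise smooth boundary, each carrying a flat coordinate $u$ with $f_N=\Phi(Nu)$. Over a piece, the function $Nu\circ\pi_{z_s}$ and the projection to $T$ identify $X$ with a part of $\Xt_E$. So the $\Lambda$-periodic functions $S$ and $M$ of Lemma \ref{hex} are defined there.

If $M(p)<\delta N$, then lifting the motion along $\Pi$ shows that $\pi_{z_t}(p)$ is reached from $\pi_{z_s}(p)$ along the vector $S(p)/N$. By Taylor's formula,
$$D=\f1N\,d\psi(S)+\f1{2N^2}\,{\rm Hess}\,\psi(S,S)+O_\psi(M^3/N^3)\;,$$
with the derivatives taken at $\pi_{z_s}(p)$. This remains true if $M(p)\geq\delta N$, since the error term then dominates. Likewise $D=O_\psi(M/N)$.

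The period cells have diameter $O(1/N)$ in $C$. So in an integral against a continuous function of $\pi_{z_s}(p)$ we may replace these periodic functions by their means, at the cost of $o(1)$. By Lemma \ref{hex} the three terms average to $0$, $-\s\Delta\psi+o(1)$ and $O_\psi(h^{3/2})$. The mean of $M^2/N^2$ is $O(h)$.

There remain the points $p$ such that $\pi_{z_s}(p)$ is within $\delta$ of $Z$. If $D(p)\neq0$, then $\pi_{z_t}(p)$ lies in the support of $\psi$. Making the identification with $\Xt_E$ at time $t$ instead, we see that $M(p)\geq\delta N$. Such points have measure $O_\psi(h^3)$. By the Cauchy--Schwarz inequality their contribution is within the stated errors.
\end{proof}

\begin{proposition}\label{heat}
There are constants $0<\s_-<\s_+$ and numbers $\e_N\to0$ such that the following holds for all large $N$ and every ray. Let $z_s\in K$, let $t$ be the first time with $n(s,t)=N^2$, and put $\s=(\tau(t)-\tau(s))/N^2$. Then $\s_-\leq\s\leq\s_+$. Moreover, for every $c\in V$ the class $c'=e^{s-t}c$ satisfies
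\be\label{block}
\|J_tc'-e^{-\s\Delta}J_sc\|\leq\e_N\|c\|_s\;,\qquad\|c'\|_t^2-\|J_tc'\|^2\leq\e_N^2\|c\|_s^2\;.
\ee
\end{proposition}
\begin{proof}
Take any sequence of such data with $N\to\infty$ and $\|c\|_s\leq1$. It is enough to find a subsequence along which $\s$ has a positive limit and the left sides in (\ref{block}) tend to zero.

For $r\in[0,1]$ let $t(r)$ be the first time $\geq s$ with $n(s,t(r))=rN^2$, so that $z_{t(r)}\in K$. Put $c(r)=e^{s-t(r)}c$ and
$$u_N(r)=J_{t(r)}c(r)\;,\quad\rho_N(r)=\|c(r)\|^2_{t(r)}\;,\quad\s_N(r)=\f{\tau(t(r))-\tau(s)}{N^2}\;.$$
The functions $\s_N$ are uniformly Lipschitz, and the $\rho_N$ are non-increasing. Let $\psi\in C_c^\infty(C\setminus Z)$ and $r<r'$. By (\ref{transport}),
\be\label{incr}
\langle u_N(r')-u_N(r),\psi\rangle=\int_Xc_1(r)\,D\,\nu+o(1)\;,
\ee
where $D$ is taken between $t(r)$ and $t(r')$. By Lemma \ref{short} this is at most $A_\psi\sqrt{r'-r}+o(1)$ in absolute value.

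Passing to a subsequence, we may therefore assume that $\s_N(r)\to\s(r)$, $\rho_N(r)\to\rho(r)$, and $u_N(r)\to u(r)$ weakly, for all $r$. The limit $u$ is weakly continuous. The function $\s(r)$ is Lipschitz, and it is non-decreasing by (\ref{moments}).

By (\ref{diss}), the quantity $e$ of Lemma \ref{energy} satisfies $\int_0^1N^2e\,dr\leq1/4$. That lemma gives in the limit
\be\label{h1}
\int_0^1\|\nabla u(r)\|^2dr\leq A\;,\qquad\int_0^1\big(\rho(r)-\|P_ku(r)\|^2\big)dr\leq\f{A}{\mu_{k+1}}\;.
\ee
Since $\rho\geq\|u\|^2$, we conclude that $\rho(r)=\|u(r)\|^2$ for almost all $r$. Call such $r$ {\em good}. For good $r$ the convergence $u_N(r)\to u(r)$ is strong, and the right side of (\ref{pyth}) tends to zero.

For good $r$ we may thus replace $c_1(r)$ in (\ref{incr}) by $\phi\circ\pi_{z_{t(r)}}$, where $\phi$ is continuous and arbitrarily close to $u(r)$. Lemma \ref{short} yields
$$\big|\langle u(r')-u(r),\psi\rangle+(\s(r')-\s(r))\langle u(r),\Delta\psi\rangle\big|\leq A_\psi(r'-r)^{3/2}\;.$$
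Sum this over fine partitions by good points and use weak continuity. We get
$$\langle u(r)-u(0),\psi\rangle=-\int_0^r\langle\nabla u,\nabla\psi\rangle\,d\s\;.$$
By (\ref{h1}) and density, this identity holds for all $\psi\in W^{1,2}(C)$, in particular for the eigenfunctions. Hence
$$u(r)=e^{-\s(r)\Delta}u(0)\;.$$
In particular $u$ is strongly continuous. Letting good $r$ tend to $1$ in the inequality $\rho(1)\leq\rho(r)=\|u(r)\|^2$, we find that $r=1$ is good.

Suppose that $\s(1)=0$. The function $\s(r)$ does not depend on $c$, so we may repeat the argument with $c=c^\psi$, where $\psi$ is any Lipschitz function with $\|\psi\|<1$. Then $u(r)=\psi$ for all $r$, and (\ref{h1}) bounds $\|\nabla\psi\|$ independently of $\psi$, which is absurd.

So $\s(1)>0$, and $e^{-\s(1)\Delta}$ is compact. Therefore $e^{-\s_N(1)\Delta}u_N(0)\to u(1)$ strongly. Since $r=1$ is good, both left sides in (\ref{block}) tend to zero.
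\end{proof}

\subsection{Proof of Theorem \ref{main} and some corollaries}
Take a ray that satisfies the conclusion of the Oseledets theorem for all $N$, and for which $\tau(t)/t\to1/2\pi$. Starting from a time $t_0$ with $z_{t_0}\in K$, cut it into consecutive segments $[t_j,t_{j+1}]$ as in Proposition \ref{heat}. Let $\s_j$ be the corresponding values of $\s$. Then
\be\label{clock}
\f1{t_m}\sum_{j<m}\s_j\to\f1{2\pi N^2}\quad\text{as }m\to\infty\;,\qquad\f m{t_m}\leq\f1{N^2}\;.
\ee
The leading growth rates of $\|e^{-t}c\|_t$, $c\in V$, are the numbers $\l_k(f_N)-1$.

Fix $k$ with $\mu_k<\mu_{k+1}$. At each time $t_j$ define
$$p(c)=\|P_kJ_{t_j}c\|\;,\qquad q(c)=\big(\|c\|_{t_j}^2-p(c)^2\big)^{1/2}\;.$$
By (\ref{pyth}) and (\ref{block}), one step $c\mapsto c'$ satisfies
$$p(c')\geq e^{-\s_j\mu_k}p(c)-\e_N\|c\|_{t_j}\;,\qquad q(c')\leq e^{-\s_j\mu_{k+1}}q(c)+2\e_N\|c\|_{t_j}\;.$$
Since $\s_-\leq\s_j\leq\s_+$, the cone $q\leq p$ is forward invariant for large $N$.

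In this cone $p(c')\geq(e^{-\s_j\mu_k}-2\e_N)p(c)$. At time $t_0$ the cone contains a $k$-dimensional subspace. Indeed, by Lemma \ref{koop} we can take the span of $c^{\psi_1},\dots,c^{\psi_k}$, where the $\psi_i$ are Lipschitz functions close to the first $k$ eigenfunctions. By (\ref{clock}),
\be\label{upper}
N^2\big(1-\l_k(f_N)\big)\leq\f{\mu_k}{2\pi}+O_k(\e_N)\;.
\ee

The classes with $p=0$ at time $t_m$ form a subspace of codimension at most $k$. By invariance of the cone they satisfy $p\leq q$ at all earlier times $t_j$. Taking a limit point in a Grassmannian as $m\to\infty$, we obtain a subspace of codimension at most $k$ on which $p\leq q$ at all times $t_j$. On it $q$ is comparable to the norm, and $q(c')\leq(e^{-\s_j\mu_{k+1}}+3\e_N)q(c)$. Therefore
\be\label{lower}
N^2\big(1-\l_{k+1}(f_N)\big)\geq\f{\mu_{k+1}}{2\pi}-O_k(\e_N)\;.
\ee

For $k=1$ the theorem is trivial. For $k\geq2$ choose $k'<k\leq k''$ with
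$$\mu_{k'}<\mu_{k'+1}=\mu_k=\mu_{k''}<\mu_{k''+1}\;.$$
Apply (\ref{lower}) to $k'$ and (\ref{upper}) to $k''$. Since $\l_{k'+1}\geq\l_k\geq\l_{k''}$, Theorem \ref{main} follows. \qed

\medskip
The Hodge norm and the intersection form determine the complex structure on $H^1(C,\R)$. So Theorem \ref{germ} and the Torelli theorem give

\begin{corollary}
Let $f$ be odd. The exponents $\l(\xi)$, viewed as a function of small $\xi\in H^1(C,\Q)$, together with the symplectic lattice $H^1(C,\Z)$, determine the period matrix of $C$ and hence the curve itself.
\end{corollary}

For the hexagonal torus choose $\xi_0\in H^1(E,\Z)$ with $\|\xi_0\|^2=2/\sqrt3$. Then
\be\label{g}
g(x)=\l(x\xi_0)=1-\f{4\pi}{3\sqrt3}\,x^2+O(x^4)
\ee
is analytic and strictly decreasing on some interval $[0,\delta]$. The numbers $g(j/N)$ with $0<j<\delta N$ are distinct Lyapunov exponents of one square-tiled surface of genus $3N+1$, namely the cyclic cover of $X_E$ defined by $\xi_0$ modulo $N$.

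\begin{corollary}\label{height}
For all $B\geq1$ and $\e>0$, at most $O(N^\e)$ of these exponents are rational numbers with denominator at most $N^B$.
\end{corollary}
\begin{proof}
A compact arc of the graph of a transcendental analytic function contains $O(H^\eta)$ rational points of height at most $H$, for every $\eta>0$ \cite{P}. This proves the claim unless the graph of $g$ lies on an irreducible algebraic curve and has infinitely many rational points. In that case the curve is defined over $\Q$, so the Taylor coefficients of $g$ at $0$ are algebraic. This contradicts (\ref{g}).
\end{proof}

\begin{remark}
By Theorem \ref{main}, the zeta-regularized product of the limits $\lim_N2\pi N^2(1-\l_k(f_N))$, $k\geq2$, is $\det\Delta$. When $f$ factors through $E$, the equilateral metric is the modulus of a holomorphic abelian differential. The formula of \cite{KK} then expresses $\det\Delta$ through the period matrix and the Bergman tau function. So the tau function enters the Lyapunov spectrum in two ways: its divisor gives the sum of the exponents, and its absolute value gives the regularized product of their limiting distances from $1$.
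\end{remark}

\end{document}
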